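# NONSTABLE K-THEORY AND FINITE DIMENSIONAL REPRESENTATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $A$ be a $C^*$-algebra of stable rank $n<\infty$, and let $A_d$ be its largest quotient whose irreducible representations have dimension at most $d$. For $m\ge n$, the groups $\pi_i(\mathcal U_\infty(A),\mathcal U_m(A))$ agree with those of $A_d$ in all degrees $i<2(d+1)(m-n+1)$, and this range is sharp. Thus, above the stable rank, the difference between nonstable and stable K-theory is determined by the finite dimensional representations. If there are none, then $\pi_i(\mathcal U_m(A))\cong K_{i+1}(A)$ for all $i\geq 0$ and $m\ge n$. We also show that the Cuntz semigroup of every separable $C^*$-algebra order-embeds into that of the Hilbert cube.

## 0. Introduction and statement of results

Let $\mathcal U_m(A)$ be the group of $m\times m$ unitary matrices over a $C^*$-algebra $A$, and let $\mathcal U_\infty(A)=\bigcup_m\mathcal U_m(A)$. Bott periodicity gives $\pi_i(\mathcal U_\infty(A))\cong K_{i+1}(A)$. Jiang [9] proved that $\mathcal U_1(A)$ already has these homotopy groups when $A$ is $\mathcal Z$-stable, and that full projections in such an algebra satisfy cancellation and comparability.

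All of these conclusions can fail, even for simple algebras ([17], [19]). The known failures are built from vector bundles over spaces of large dimension, which suggests that nonstable phenomena always come from classical topology. We prove two theorems of this kind, one for unitaries and one for comparison. Neither needs simplicity, nuclearity or any divisibility.

For $d\ge0$, let $J_d$ be the intersection of the kernels of all irreducible representations of $A$ of dimension at most $d$, and put $A_d=A/J_d$. In particular, $A_0=0$.

**Theorem 1.** *Let $A$ be a $C^*$-algebra of stable rank $n<\infty$. Let $m\ge n$ and $d\ge 0$, and put $N=2(d+1)(m-n+1)$. Then the natural map*
$$\pi_i\big(\mathcal U_\infty(A),\mathcal U_m(A)\big)\longrightarrow\pi_i\big(\mathcal U_\infty(A_d),\mathcal U_m(A_d)\big)$$
*is bijective for $1\le i<N$ and surjective for $i=N$.*

These relative groups measure exactly the failure of $\pi_i(\mathcal U_m(A))\to K_{i+1}(A)$ to be an isomorphism. By Theorem 1, each of them can be computed in a subhomogeneous quotient. The case $A_d=0$, and the method of proof, give the following.

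**Theorem 2.** *Let $A$ be a $C^*$-algebra of stable rank $n<\infty$, let $m\ge n$, and let $T$ be a compact Hausdorff space.*

(a) *Suppose that every irreducible representation of $A$ has dimension at least $d\geq 1$. Then $\pi_i(\mathcal U_m(A))\to K_{i+1}(A)$ is bijective for $i\le 2d(m-n+1)-2$ and surjective in the next degree. Moreover,*
$$\operatorname{sr}(C(T)\otimes A)\le n+\left\lceil \frac{\dim T}{2d}\right\rceil .$$

(b) *Suppose that $A$ has no finite dimensional representations. Then $\pi_i(\mathcal U_m(A))\to K_{i+1}(A)$ is bijective for all $i\ge0$, and $\operatorname{sr}(C(T)\otimes A)\le n+1$.*

(c) *If $A$ is unital and has a finite dimensional representation, then $\pi_i(\mathcal U_m(A))\to K_{i+1}(A)$ is not surjective for some $i$.*

For $A=\mathbb C$, part (a) is the classical stable range of the unitary groups. The range is sharp for every $d$, $n$ and $m$ (Remark 2.9). Part (b) applies, for instance, to Villadsen's simple algebras of higher stable rank [20], which are not $\mathcal Z$-stable.

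We turn next to comparison, where no hypothesis on the stable rank is needed. Write $\operatorname{Cu}(A)$ for the Cuntz semigroup and $Q$ for the Hilbert cube.

**Theorem 3.** *For every separable $C^*$-algebra $A$ there is a map $\Phi:\operatorname{Cu}(A)\to\operatorname{Cu}(C(Q))$ that preserves sums and suprema of increasing sequences, and satisfies*
$$x\le y\iff \Phi(x)\le\Phi(y).$$

So every failure of comparison in a separable $C^*$-algebra already occurs among continuous fields of Hilbert spaces over $Q$.

For general algebras of stable rank $n$, the earlier results give a stable range of roughly $i\le m-n$ (Corach and Larotonda [2], Rieffel [15]), and the estimate $\operatorname{sr}(C(T)\otimes A)\le n+\dim T$ (Nagisa, Osaka and Phillips [12]). Stability in all degrees has been obtained from tensor decompositions or divisibility ([9], [15], [18]), and for simple algebras of real rank zero and stable rank one (Zhang [21]). Recently Evington, Hua, Schafhauser, Seth, Tikuisis and White [5] obtained it for unital simple pure algebras whose quasitraces are traces. The stable rank of subhomogeneous algebras is known from Brown [1]. Theorem 1 says nothing when $m<\operatorname{sr}(A)$. It therefore complements Jiang's theorem and the result of [5], and does not contain them.

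*Ideals are closed and two-sided, and representations are non-zero. Separability is used only in §3.*

In §1 we fix notation, collect standard facts, and describe the strategy. Theorems 1 and 2 are proved in §2, and Theorem 3 in §3.

## 1. Preliminaries

**Notation 1.1.** Let $A$ be a $C^*$-algebra.

1. $A^+$ is $A$ with a new unit adjoined, even if $A$ is unital. Representations of $A$ are extended unitally to $A^+$.
2. $GL_m(A)$ is the group of invertible $g\in\mathbf M_m(A^+)$ with $g-1\in \mathbf M_m(A)$, and $\mathcal U_m(A)$ is its unitary subgroup. Polar decomposition retracts $GL_m(A)$ onto $\mathcal U_m(A)$, compatibly with the inclusions $g\mapsto g\oplus1$.
3. $\mathbf e$ is the column $(0,\dots,0,1)^t$ in $(A^+)^m$, and
$$L_m(A)=\{x\in \mathbf e+A^m: x^*x\text{ is invertible in }A^+\}.$$
This is an open subset of the affine space $\mathbf e+A^m$.
4. $I^k=[0,1]^k$, and $E_{ij}$ are the matrix units of $\mathbf M_r$.

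For unital $A$, the sets in (2) and (3) are the usual groups and the usual space of unimodular columns.

By definition [14], $\operatorname{sr}(A)\le n$ if the left invertible columns are dense in $(A^+)^n$. Equivalently, $L_n(A)$ is dense in $\mathbf e+A^n$. To pass between the two conditions, multiply by an invertible scalar matrix that carries the scalar part of a column to $\mathbf e$.

We use the following facts from [14]. Stable rank does not increase on passing to ideals or quotients, and for compact Hausdorff $K$,
$$\operatorname{sr}\big(C(K,\mathbf M_j)\big)\le m\iff \dim K\le 2j(m-1)+1. \tag{1.1}$$
Formula (1.1) combines Proposition 1.7 and Theorem 6.1 of [14].

The irreducible representations of dimension at most $d$ form a closed subset of the spectrum $\widehat A$ ([4], 3.6.3). Hence those of $A_d$ have dimension at most $d$, and those of $J_d$ have dimension at least $d+1$. The subquotient $J_{d-1}/J_d$ is $d$-homogeneous or zero.

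The next lemma is standard (cf. [2], [15], [18]).

**Lemma 1.2.**

(1) *Every path $x_s$ in $L_m(A)$ has the form $g_sx_0$, where $g_s$ is a path in $GL_m(A)$ with $g_0=1$.*

(2) *For $i\ge1$, there is a natural bijection $\pi_i(GL_m(A),GL_{m-1}(A))\cong\pi_i(L_m(A),\mathbf e)$, which is a group isomorphism for $i\ge2$. If $L_m(A)$ is connected, then $GL_{m-1}(A)$ meets every component of $GL_m(A)$.*

(3) *If $J$ is an ideal of $A$, then $L_m(A)\to L_m(A/J)$ is a Serre fibration whose fibre over $\mathbf e$ is $L_m(J)$.*

*Proof.* For $x'$ close to $x$, the matrix $1+(x'-x)(x^*x)^{-1}x^*$ lies in $GL_m(A)$ and sends $x$ to $x'$. Subdividing the path gives (1).

Applying (1) to $C(I^k,A)$ shows that $g\mapsto g\mathbf e$ is a Serre fibration. Its fibre over $\mathbf e$ consists of block triangular matrices and retracts onto $GL_{m-1}(A)$. This gives (2).

For (3), apply (1) to $C(I^k,A/J)$ and lift the resulting path of invertibles to $C(I^k,A)$. The fibre is $L_m(J)$ by spectral permanence. $\square$

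**Definition 1.3.** Let $X$ be a closed affine subspace of a Banach space. An open set $G\subseteq X$ is *$k$-dense* if $C(I^k,G)$ is dense in $C(I^k,X)$.

A $k$-dense set is $k'$-dense for all $k'\le k$. Note also that $C(I^k,G)$ is open in $C(I^k,X)$, and that $L_m(A)$ is $k$-dense exactly when $\operatorname{sr}(C(I^k)\otimes A)\le m$.

**Lemma 1.4.** *Let $G\subseteq X$ be $k$-dense.*

(1) *$\pi_i(G)=0$ for $i<k$.*

(2) *$C(T,G)$ is dense in $C(T,X)$ if $T$ is compact Hausdorff and $\dim T\le k$. If $G$ is $k$-dense for every $k$, no bound on $\dim T$ is needed.*

*Proof.* Extend a map $S^i\to G$ to a map of the ball into $X$, and approximate the extension by a map into $G$. If the approximation is close enough, the two boundary maps are linearly homotopic in $G$. This proves (1).

For (2), a map $T\to X$ is approximated by one that factors through the nerve $P$ of a finite open cover, and we can take $\dim P\le\dim T$. For each simplex $\sigma$ of $P$, the restriction $C(P,X)\to C(\sigma,X)$ is an open map. So the maps sending $\sigma$ into $G$ form a dense open set. Intersect these finitely many sets. $\square$

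We also need a familiar form of Glimm's lemma.

**Lemma 1.5.** *Let $\pi$ be an irreducible representation of $B$ of dimension at least $r$, and let $\eta\neq0$ be a vector. There is a $*$-homomorphism $\psi:C_0(0,1]\otimes\mathbf M_r\to B$ with $\pi(\psi(f\otimes E_{11}))\eta=f(1)\eta$ for all $f$.*

*Proof.* Choose an $r$-dimensional subspace containing $\eta$. Identify its operators with $\mathbf M_r$ so that $E_{11}$ projects onto $\mathbb C\eta$. By Kadison's transitivity theorem, the elements of $B$ for which this subspace is reducing form a $C^*$-subalgebra that maps onto $\mathbf M_r$. The algebra $C_0(0,1]\otimes\mathbf M_r$ is projective ([11], Theorem 10.2.1), so evaluation at $1$ lifts. $\square$

*Remark 1.6.* Here is the strategy of §2. To move a path of columns into $L_{n+1}(A)$, one can change one coordinate at a time, keeping the other $n$ coordinates fixed and unimodular. This uses up one coordinate for each parameter, and explains the earlier range $i\le m-n$.

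We move instead along the graph of a map from a small piece of the extra coordinate into the other $n$. Such a move lowers the available rank by only one. A single extra coordinate then absorbs $k$ parameters, provided that all irreducible representations have dimension at least $k$. The representations of smaller dimension are handled by classical dimension theory, which supplies the sharp constant.

## 2. Homotopy groups of the unitary groups

We begin with a general position lemma in which no algebra appears.

**Lemma 2.1.** *Let $X$ be a translate of a Banach space $X_0$, and let $G\subseteq X$ be open. Let $\mathcal V$ be a family of linear subspaces whose span is dense in $X_0$. Suppose that for each $V\in\mathcal V$ there is a $k$-dense open set $G_V\subseteq X$ with $G_V+V\subseteq G$. Then $G$ is $(k+1)$-dense.*

*Proof.* Regard a map $I^{k+1}\to X$ as a path $\gamma$ in $C(I^k,X)$. The span $\Sigma$ of the algebraic tensor products $C(I^k)\otimes V$, for $V\in\mathcal V$, is dense in $C(I^k,X_0)$. So $\gamma$ is uniformly close to a polygonal path whose increments lie in $\Sigma$.

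Write each increment as $\delta_1+\dots+\delta_r$, with each $\delta_l$ in a single $C(I^k)\otimes V$. Replace the corresponding edge by $M$ repetitions of the steps $\delta_1/M,\dots,\delta_r/M$. For large $M$, we obtain a polygonal path close to $\gamma$, with vertices $\gamma_0,\dots,\gamma_p$, such that $\gamma_j-\gamma_{j-1}$ takes its values in some $V_j\in\mathcal V$.

For each $j$, the set of $\theta\in C(I^k,X_0)$ with $\gamma_j+\theta\in C(I^k,G_{V_j})$ is dense and open. Choose a small $\theta$ in all of these sets, and translate the polygonal path by $\theta$. Its $j$-th edge then takes values in $G_{V_j}+V_j\subseteq G$. $\square$

The induction has to keep track of how much of the extra coordinate is still available.

**Definition 2.2.** Let $J$ be a $C^*$-algebra. A *weight* is a positive element $t\in J^+$ with $t-1\in J$. It has *rank at least $k$* if $\operatorname{rank}\pi(t)\ge k$ for every irreducible representation $\pi$ of $J$.

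**Lemma 2.3.** *Let $t$ be a weight of rank at least $k+1$. Call $c\in J_+$ movable if there is a weight $t'$ of rank at least $k$ with*
$$t'\in\overline{J^+t}\quad\text{and}\quad t'c=0. \tag{2.1}$$
*Then the right ideals $cJ$, with $c$ movable, span a dense subspace of $J$.*

*Proof.* A proper closed right ideal is annihilated by a pure state ([4], 2.9.5). So it is enough to show that, for every irreducible representation $\pi$ of $J$ on $H$ and every $\eta\ne0$ in $H$, some movable $c$ has $\pi(c)\eta\neq0$.

We use the following fact ([13], §4.1). For positive $s\in J^+$, restriction to the hereditary subalgebra $\overline{sJs}$ identifies the open set $\{\sigma\in\widehat J:\sigma(s)\ne0\}$ with the spectrum of $\overline{sJs}$. The restricted representation acts on the closure of the range of $\sigma(s)$. In particular, $\{\sigma:\operatorname{rank}\sigma(s)\ge k+1\}$ is open in $\widehat J$.

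**The case $\pi(t)\eta=0$.** The open sets $\{\sigma:\operatorname{rank}\sigma((t-\varepsilon)_+)\ge k+1\}$ increase as $\varepsilon$ decreases to $0$, and they cover $\widehat J$. One of them, with $0<\varepsilon<1/2$, therefore contains the compact set $\{\sigma:\|\sigma(1-t)\|\ge1/2\}$ ([4], 3.3.7). For $\sigma$ outside this compact set, $\sigma((t-\varepsilon)_+)$ is invertible, and so has rank $\dim\sigma\geq k+1$. Hence
$$t'=(1-\varepsilon)^{-1}(t-\varepsilon)_+$$
is a weight of rank at least $k+1$. With $c=(\varepsilon-t)_+\in J$, condition (2.1) holds, and $\pi(c)\eta=\varepsilon\eta\ne0$.

**The case $\pi(t)\eta\ne0$.** The projection $\eta'$ of $\eta$ onto $\overline{\pi(t)H}$ is non-zero. The algebra $B=\overline{tJt}$ acts irreducibly on this subspace, which has dimension at least $k+1$. Apply Lemma 1.5 to $\eta'$ to get $\psi:C_0(0,1]\otimes\mathbf M_{k+1}\to B$. Choose $f,g\in C_0(0,1]$ with values in $[0,1]$ such that $f(1)=1$ and $fg=f$. Put
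$$c=\psi(f\otimes E_{11}),\qquad h=\psi(g\otimes E_{11}),\qquad t'=(1-h)t(1-h).$$
Then $\pi(c)\eta=\eta'\neq0$, and $t'$ is a weight. Condition (2.1) holds because $h\in B\subseteq\overline{J^+t}$ and $(1-h)c=0$.

It remains to bound the rank of $t'$. Let $\sigma$ be an irreducible representation of $J$. If $\sigma(h)=0$, then $\sigma(t')=\sigma(t)$. Otherwise the $k$ operators $\sigma(\psi(g\otimes E_{ii}))$, for $2\le i\le k+1$, are non-zero and mutually orthogonal. Their ranges lie in the closure of the range of $\sigma(t^{1/2})$ and are fixed pointwise by $1-\sigma(h)$. So they lie in the closure of the range of $\sigma((1-h)t^{1/2})$, which is also the closure of the range of $\sigma(t')$. In both cases $\operatorname{rank}\sigma(t')\ge k$. $\square$

The main step is the following.

**Proposition 2.4.** *Suppose that $\operatorname{sr}(J)\le n$ and that every irreducible representation of $J$ has dimension at least $k$. Then $L_m(J)$ is $k$-dense for every $m>n$.*

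*Proof.* Additional coordinates preserve left invertibility, so we may take $m=n+1$. Write the points of $X=\mathbf e+J^{n+1}$ as $(w,x)$, with $w\in J$ and $x\in\mathbf e+J^n$. For a weight $t$, set
$$G(t)=\{(w,x)\in X:\ w^*tw+x^*x\text{ is invertible}\}.$$
We prove, by induction on $k$, that $G(t)$ is $k$-dense whenever $t$ has rank at least $k$. The proposition is the case $t=1$.

For $k=0$, the set $G(t)$ contains $J\times L_n(J)$, which is dense.

Now let $t$ have rank at least $k+1$. Let $c$ be movable, with $t'$ as in (2.1), and let $y\in(J^+)^n$. Define
$$V=\{(ca,\;ytca):a\in J\},\qquad \Theta(w,x)=(w,\;x-ytw),\qquad G_V=\Theta^{-1}(G(t')).$$
The map $\Theta$ is an affine homeomorphism of $X$. So $G_V$ is open, and it is $k$-dense by the induction hypothesis. We check the remaining hypotheses of Lemma 2.1.

**$G_V$ is invariant under $V$.** We have
$$\Theta(w+ca,\;x+ytca)=(w+ca,\;x-ytw).$$
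Since $t'c=0$, we also have $(w+ca)^*t'(w+ca)=w^*t'w$. Hence $G_V+V=G_V$.

**$G_V$ is contained in $G(t)$.** Suppose $(w,x)\notin G(t)$. Then some state of $J^+$ vanishes on $w^*tw+x^*x$. In its GNS representation $\sigma$, the cyclic vector $\xi$ satisfies $\sigma(tw)\xi=0$ and $\sigma(x)\xi=0$. Therefore $\sigma(x-ytw)\xi=0$. Since $t'\in\overline{J^+t}$, also $\sigma(t'w)\xi=0$. Thus $\Theta(w,x)\notin G(t')$.

**The subspaces $V$ have dense span.** Let $\Sigma$ be their closed span, as $c$ and $y$ vary. Taking $y=0$ and using Lemma 2.3, we see that $\Sigma\supseteq J\times0$. Hence $\Sigma$ contains every $(0,ytca)$. By Lemma 2.3 again, it contains every $(0,ytb)$ with $b\in J$. The ideal of $J$ generated by $tJ$ is all of $J$, since no irreducible representation kills $t$. So $\Sigma\supseteq 0\times J^n$.

By Lemma 2.1, $G(t)$ is $(k+1)$-dense. $\square$

Two further lemmas deal with the small representations. The first is a form of the known stable rank formula for homogeneous algebras (cf. [1]). The second is Rieffel's argument for extensions ([14], Theorem 4.11).

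**Lemma 2.5.** *Let $B$ be $j$-homogeneous with $\operatorname{sr}(B)\le n$, and let $m>n$. Then $L_m(B)$ is $2j(m-n)$-dense.*

*Proof.* Put $k=2j(m-n)$. By [7], $B$ is the algebra of sections vanishing at infinity of a locally trivial $\mathbf M_j$-bundle over the locally compact Hausdorff space $\widehat B$.

Let $K\subseteq\widehat B$ be a compact set over which the bundle is trivial. Then $C(K,\mathbf M_j)$ is a quotient of $B$, so (1.1) gives $\dim K\le2j(n-1)+1$. Hence $\dim(I^k\times K)\le 2j(m-1)+1$. By (1.1) again, $C(I^k\times K,\mathbf M_j)$ has stable rank at most $m$. Since quotient maps are open, the maps $I^k\to\mathbf e+B^m$ that are left invertible over $I^k\times K$ form a dense open set.

Now let $x:I^k\to\mathbf e+B^m$ be continuous. The set of $\sigma\in\widehat B$ with $\sup_p\|\sigma(x(p)-\mathbf e)\|\ge1/3$ is compact. Cover it by finitely many sets $K$ as above. There are maps $x'$ arbitrarily close to $x$ that are left invertible over each $I^k\times K$. If $\|x'-x\|<1/3$, then $\|\sigma(x'(p)-\mathbf e)\|<2/3$ for all other $\sigma$. So $x'(p)$ is left invertible in every irreducible representation of $B^+$, and hence lies in $L_m(B)$. $\square$

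**Lemma 2.6.** *Let $J$ be an ideal of $A$, and let $k\ge1$. If $L_m(J)$ and $L_m(A/J)$ are $k$-dense, then so is $L_m(A)$.*

*Proof.* Let $x:I^k\to\mathbf e+A^m$ be continuous. After a small perturbation, its image $\bar x$ takes values in $L_m(A/J)$. This space is connected by Lemma 1.4, and $I^k$ is contractible, so $\bar x$ is homotopic to the constant map $\mathbf e$.

By Lemma 1.2(1), $\bar x=\bar g\mathbf e$ for some $\bar g$ in the identity component of $GL_m(C(I^k,A/J))$. Lift $\bar g$ to $g\in GL_m(C(I^k,A))$. Then $g^{-1}x$ takes values in $\mathbf e+J^m$, so it is a limit of maps $x'$ into $L_m(J)$. The maps $gx'$ take values in $L_m(A)$ and converge to $x$. $\square$

**Theorem 2.7.** *Suppose that $\operatorname{sr}(A)\le n$ and that every irreducible representation of $A$ has dimension at least $d\geq 1$. For $m>n$, the space $L_m(A)$ is $2d(m-n)$-dense. In particular,*
$$\pi_i(L_m(A))=0\qquad\text{for } i<2d(m-n).$$

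*Proof.* Put $k=2d(m-n)$, and consider the chain of ideals
$$A=J_{d-1}\supseteq J_d\supseteq\dots\supseteq J_k .$$
All of them, and all of their quotients, have stable rank at most $n$. By Proposition 2.4, $L_m(J_k)$ is $k$-dense. For $d\le j\le k$, Lemma 2.5 shows that $L_m(J_{j-1}/J_j)$ is $2j(m-n)$-dense, and hence $k$-dense. Now apply Lemma 2.6 for $j=k,k-1,\dots,d$. The last assertion follows from Lemma 1.4(1). $\square$

*Proof of Theorem 1.* Let $r>m$. Theorem 2.7, with lower bound $1$ on the dimensions, shows that $L_r(A)$ and $L_r(A_d)$ are simply connected. Applied to $J_d$, it gives $\pi_i(L_r(J_d))=0$ for $i<2(d+1)(r-n)$, and hence for $i<N$. By Lemma 1.2(3), the map
$$\pi_i(L_r(A))\to\pi_i(L_r(A_d)) \tag{2.2}$$
is bijective for $i<N$ and surjective for $i=N$.

By Lemma 1.2(2), the triple $(GL_r,GL_{r-1},GL_m)$ gives, for both $A$ and $A_d$, a natural exact sequence
$$\cdots\to\pi_{i+1}(L_r)\to\pi_i(GL_{r-1},GL_m)\to\pi_i(GL_r,GL_m)\to\pi_i(L_r)\to\cdots .$$
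By induction on $r$, the relative sets $\pi_1(GL_r,GL_m)$ are trivial. The higher terms are abelian groups, since we are dealing with pairs of topological groups. A second induction, using (2.2) and the five lemma, shows that
$$\pi_i(GL_r(A),GL_m(A))\to\pi_i(GL_r(A_d),GL_m(A_d))$$
is bijective for $i<N$ and surjective for $i=N$. Let $r\to\infty$, and retract onto the unitary groups. $\square$

*Proof of Theorem 2.* (a) Here $A_{d-1}=0$. Theorem 1 therefore gives $\pi_i(\mathcal U_\infty(A),\mathcal U_m(A))=0$ for $1\le i<2d(m-n+1)$. By Lemma 1.2(2) and Theorem 2.7, $\mathcal U_m(A)$ meets every component of $\mathcal U_\infty(A)$. The exact sequence of the pair gives the first assertion. The estimate for the stable rank follows from Theorem 2.7 and Lemma 1.4(2).

(b) The hypothesis of (a) holds for every $d$. This gives the first assertion, and shows that $L_{n+1}(A)$ is $k$-dense for every $k$. Now apply Lemma 1.4(2).

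(c) There is a unital $*$-homomorphism $A\to\mathbf M_d$ for some $d$. Fix $j>md$. Let $\beta\in\pi_{2j-1}(\mathcal U_\infty(A))$ be the image of a generator of $\pi_{2j-1}(\mathcal U_\infty(\mathbb C))\cong\mathbb Z$. The image of $\beta$ in $\pi_{2j-1}(\mathcal U_\infty(\mathbf M_d))\cong\mathbb Z$ is $\pm d$. If $\beta$ came from $\mathcal U_m(A)$, this image would come from $\pi_{2j-1}(U(md))$. That is impossible, because the latter group is finite. $\square$

The same argument locates the stable rank of $C(I^k)\otimes A$ in a subhomogeneous quotient, up to one ambiguity.

**Corollary 2.8.** *Let $\operatorname{sr}(A)=n<\infty$ and $1\le k\le2(d+1)$, and put $s=\operatorname{sr}(C(I^k)\otimes A_d)$. Then*
$$\max(n,s)\le\operatorname{sr}(C(I^k)\otimes A)\le\max(n+1,s).$$

*Proof.* The lower bound holds because $A$ and $C(I^k)\otimes A_d$ are quotients of $C(I^k)\otimes A$. For the upper bound, put $m=\max(n+1,s)$. Then $L_m(A_d)$ is $k$-dense by the definition of $s$, and $L_m(J_d)$ is $k$-dense by Theorem 2.7. Apply Lemma 2.6. $\square$

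*Remark 2.9.* The ranges above cannot be improved. Let $j=2d(n-1)+1$ and $A=C(S^j,\mathbf M_d)$. By (1.1), $\operatorname{sr}(A)=n$. Up to homotopy, $L_r(A)$ is the space of maps from $S^j$ to the Stiefel manifold $W$ of orthonormal $d$-frames in $\mathbb C^{rd}$. Now $\pi_{2d(r-1)+1}(W)\cong\mathbb Z$, and $\pi_{i+j}(W)$ embeds in $\pi_i(L_r(A))$ for $i\ge1$. Hence
$$\pi_{2d(r-n)}(L_r(A))\ne0\qquad\text{for } r>n.$$
Take $r=m+1$ and $i=2d(m-n+1)$. By Theorem 2.7, the later spaces $L_{m+2}(A), L_{m+3}(A),\dots$ are all $(i+1)$-connected. So $\pi_i(\mathcal U_\infty(A),\mathcal U_m(A))\cong\pi_i(L_{m+1}(A))\neq0$, although $A_{d-1}=0$.

The reduced $C^*$-algebra of a non-amenable group has no finite dimensional representations. By Theorem 2(b), Jiang's formula holds for all large matrix algebras over it as soon as its stable rank is finite. We have not been able to settle the following.

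**Question 2.10.** Does $C^*_r(G)$ have finite stable rank whenever it is simple?

## 3. Comparison of positive elements

Infinite dimensional Hilbert bundles without nowhere vanishing sections go back to Dixmier and Douady [6]. Rørdam [17] used such bundles to build a simple algebra with both a finite and an infinite projection. We show that the absence of such a section is, in every separable $C^*$-algebra, the only obstruction to comparison.

**Notation 3.1.** Let $A\ne0$ be separable, and put $D=A\otimes\mathcal K$. Let $S$ be the set of positive functionals on $D$ of norm at most $1$, with the weak$^*$ topology. It is affinely homeomorphic to an infinite dimensional compact convex subset of $\ell^2$. By Keller's theorem [10], $S$ is homeomorphic to $Q$.

Let $\mathcal E$ be the Hilbert $C(S)$-module obtained, by separation and completion, from the algebraic tensor product $D\otimes C(S)$ with inner product
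$$\langle x\otimes f,\;y\otimes g\rangle(\varphi)=\overline{f(\varphi)}\,g(\varphi)\,\varphi(x^*y).$$
This is the field of GNS spaces of $D$. It is countably generated, and $D$ acts on it by left multiplication. For $a\in D_+$, put $\mathcal E_a=\overline{a\mathcal E}$. We write $\precsim$ for Cuntz subequivalence.

The main point is that coefficients which depend continuously on the state are no better than constant ones.

**Proposition 3.2.** *Let $h,b\in D_+$. Let $K\subseteq S$ be a compact convex set that contains the state $\omega(h\,\cdot\,h)/\omega(h^2)$ for every state $\omega$ with $\omega(h^2)>0$. If some $\zeta\in\mathcal E_b$ satisfies $\langle\zeta,\zeta\rangle(\varphi)>0$ for all $\varphi\in K$, then $h\precsim b$.*

*Proof.* We may assume $h\ne0$, so that $K\neq\emptyset$. Since $K$ is compact, we may also assume that $\zeta$ is a finite sum $\sum_i y_i\otimes f_i$ with $y_i\in bD$. Put $y(\varphi)=\sum_if_i(\varphi)y_i$. Then $y:K\to bD$ is norm continuous, and
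$$\varphi\big(y(\varphi)^*y(\varphi)\big)>0\qquad\text{for all }\varphi\in K. \tag{3.1}$$
For $\varphi\in K$, let
$$Z(\varphi)=\{\varphi'\in K:\varphi'(y(\varphi)^*y(\varphi))=0\}.$$
These sets are compact and convex, and the correspondence $Z$ has closed graph. Suppose that all of them are non-empty. The Kakutani–Fan–Glicksberg theorem [8] then gives a point $\varphi\in Z(\varphi)$, contradicting (3.1).

So $Z(\varphi_0)=\emptyset$ for some $\varphi_0$. Put $c=y(\varphi_0)^*y(\varphi_0)$, and note that $c\precsim b$. By compactness, there is $\delta>0$ with $\varphi(c)\ge\delta$ for all $\varphi\in K$. Hence $\omega(hch)\ge\delta\,\omega(h^2)$ for every state $\omega$, that is, $hch\ge\delta h^2$. Therefore $h\precsim hch\precsim c\precsim b$. $\square$

For projections this gives an exact criterion.

**Corollary 3.3.** *Let $p,q\in D$ be projections. Then $p$ is equivalent to a subprojection of $q$ if and only if the field $\mathcal E_q$ has a section that vanishes nowhere on $\{\varphi\in S:\varphi(p)=1\}$.*

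*Proof.* If $v^*v=p$ and $vv^*\le q$, take the section $v\otimes1$. The converse is Proposition 3.2 with $h=p$ and $b=q$. $\square$

To prove Theorem 3, we use the description of the Cuntz semigroup by Hilbert modules [3]. Every countably generated Hilbert module $F$ over a $C^*$-algebra $C$ is isomorphic to $\overline{f(\ell^2\otimes C)}$ for some $f\in(C\otimes\mathcal K)_+$, and $[F]=[f]\in \operatorname{Cu}(C)$ is well defined. Direct sums correspond to sums, and inclusions give inequalities. The closure of the union of an increasing sequence of submodules represents their supremum.

We need one consequence of the definition:
$$\text{if }[F]\le[F']\text{ and }\eta\in F,\text{ then }\langle\eta,\eta\rangle\text{ lies in the closure of }\{\langle\zeta,\zeta\rangle:\zeta\in F'\}. \tag{3.2}$$
Indeed, let $f$ and $f'$ represent $F$ and $F'$, and write $f=\lim z_j^*f'z_j$. Approximate $\eta$ by some $f^{1/2}\theta$, and take $\zeta=(f')^{1/2}z_j\theta$ with $j$ large.

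*Proof of Theorem 3.* The case $A=0$ is trivial. Otherwise, identify $S$ with $Q$ and define $\Phi([a])=[\mathcal E_a]$.

Suppose $a\precsim b$, and let $\varepsilon>0$. By Rørdam's lemma ([16], Proposition 2.4), there is $z\in D$ with $z^*z=(a-\varepsilon)_+$ and $zz^*\in\overline{bDb}$. The map $|z|\xi\mapsto z\xi$ gives an isomorphism $\mathcal E_{(a-\varepsilon)_+}\cong\mathcal E_{zz^*}$, and $\mathcal E_{zz^*}\subseteq\mathcal E_b$. Moreover,
$$[\mathcal E_a]=\sup_{\varepsilon>0}\,[\mathcal E_{(a-\varepsilon)_+}]. \tag{3.3}$$
Hence $[\mathcal E_a]\le[\mathcal E_b]$. So $\Phi$ is well defined and preserves order.

If $ab=0$, then $\mathcal E_{a+b}=\mathcal E_a\oplus\mathcal E_b$. Since $D$ is stable, any two classes have orthogonal representatives, so $\Phi$ is additive. If $[a]$ is the supremum of an increasing sequence $[a_j]$, then each $(a-\varepsilon)_+$ is subequivalent to some $a_j$. By (3.3), $\Phi$ preserves this supremum.

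Finally, suppose $[\mathcal E_a]\le[\mathcal E_b]$, and let $\varepsilon>0$. The element $\eta=a^{1/2}\otimes1$ lies in $\mathcal E_a$, and $\langle\eta,\eta\rangle(\varphi)=\varphi(a)$. By (3.2), some $\zeta\in\mathcal E_b$ vanishes nowhere on the compact convex set
$$K=\{\varphi\in S:\varphi(a)\ge\varepsilon\}.$$
Put $h=(a-\varepsilon)_+$. Since $hah\ge\varepsilon h^2$, the set $K$ satisfies the hypothesis of Proposition 3.2. Hence $(a-\varepsilon)_+\precsim b$. As $\varepsilon$ was arbitrary, $a\precsim b$. $\square$

*Remark 3.4.* In general, $\Phi$ does not send classes of projections to classes of projections, and no embedding could do so, since $C(Q)$ is stably finite. Thus Theorem 3 realizes the comparison theory of $A$ by fields of Hilbert spaces whose fibres may be infinite dimensional. Theorem 1 shows that, for the homotopy groups of unitary groups above the stable rank, finite dimensional fibres suffice.
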